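\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\st}{{\rm st}}
\newcommand{\lk}{{\rm lk}}

\begin{document}

\title[Quantum permutations and group factors]{Quantum permutations and commensurability of group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two right-angled Artin groups with finite outer automorphism groups have commensurable von Neumann algebras exactly when their graphs are related by a quantum permutation with matrix entries, commuting along edges. They are von Neumann equivalent exactly when certain counts of planar diagrams agree. Both problems are undecidable. We also obtain finitely presented groups with isomorphic group algebras which are neither quasi-isometric nor measure equivalent.
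\end{abstract}

\maketitle

\section*{Introduction}

Wang showed in \cite{wa} that a finite set has more symmetries than its permutations. A permutation matrix can be replaced by a magic unitary, whose entries are projections which need not commute. Banica and Collins computed in \cite{bc} the Haar functional of the resulting quantum group, as a sum over non-crossing partitions. Three expectations stand behind their work:
\begin{enumerate}
\item Quantum permutations should be the natural symmetries of noncommutative objects.
\item They should have a bearing on Jones' theory of subfactors.
\item Analytic questions about them should reduce to counting diagrams.
\end{enumerate}

The best known confirmation of (1) is the free de Finetti theorem of K\"ostler and Speicher \cite{ks}, where quantum symmetry is a hypothesis. In this paper it is a conclusion. We solve a classification problem whose statement involves only discrete groups and finite index subfactors, and whose answer is given by quantum permutations.

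The right-angled Artin group $A_X$ of a finite graph $X$ is generated by the vertices, with adjacent vertices commuting. We consider graphs with at least two vertices for which ${\rm Out}(A_X)$ is finite, so that $L(A_X)$ is a II$_1$ factor. Two II$_1$ factors are \emph{commensurable} if one is a finite index subfactor of an amplification of the other. Two groups are \emph{von Neumann equivalent} if they satisfy the definition of measure equivalence, with the measure space replaced by a semifinite von Neumann algebra \cite{ipr}.

A \emph{strong quantum isomorphism} $X\to Y$ is a magic unitary which intertwines the adjacency matrices, and whose entries commute along edges. Our main result is that each relation on the left below holds if and only if such a matrix exists over an algebra of the kind shown.
\begin{center}
\begin{tabular}[t]{|l|l|l|}
\hline relation between $A_X$ and $A_Y$&algebra of entries&decidable\\
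\hline isomorphic factors&$\mathbb C$&yes\\
\hline measure equivalence&commutative&yes\\
\hline commensurable factors&$M_m(\mathbb C)$&no\\
\hline von Neumann equivalence&tracial&no\\
\hline
\end{tabular}
\end{center}
\bigskip

By a theorem of Man\v cinska and Roberson \cite{mr}, the last line becomes a counting criterion. If $X',Y'$ are the barycentric subdivisions, then $A_X$ and $A_Y$ are von Neumann equivalent if and only if
$$|{\rm Hom}(P,X')|=|{\rm Hom}(P,Y')|\quad\mbox{for all planar graphs }P.$$

The first two lines say that $X\simeq Y$, and are known. They are due to Horbez and Ioana \cite{hi} and to Horbez and Huang \cite{hh} respectively. Quasi-isometry also forces $X\simeq Y$, by Huang \cite{hu}. Rigidity of graph products up to von Neumann equivalence was studied by Drimbe and Vaes \cite{dv}. To our knowledge the last two lines are new. Our proof gives all four at once.

As an application, we find graphs for which
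$$\mathbb C[A_X\rtimes\mathbb Z_2^2]\simeq\mathbb C[A_Y\rtimes\mathbb Z_2^2]$$
as tracial $*$-algebras, although the two groups are neither measure equivalent nor quasi-isometric. Shlyakhtenko asked whether groups with isomorphic factors are measure equivalent. A negative answer already follows from \cite{ga} and the recently announced isomorphism $L(\mathbb F_2)\simeq L(\mathbb F_\infty)$ \cite{oa}. Our example is independent of this, and holds at the level of group algebras.

Several ideas come from earlier work. The passage through the extension graph of Kim and Koberda \cite{kk}, and the use of separating stars, follow \cite{hu}, \cite{hh}. The analytic step is a form of Popa's spectral gap argument \cite{po}, applied to a Gaussian deformation as in \cite{si}. The graphs of linear systems are adapted from \cite{at}. The isomorphism of group algebras is a cocycle twisting, in the spirit of \cite{mrv}, \cite{beh}.

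Sections 1--2 contain the definitions and the passage from quantum isomorphisms to couplings. The converse is proved in 3--5, and the applications are in 6.

\section{Quantum isomorphisms}

Graphs are simple, and $\sim$ denotes adjacency. A tracial algebra is a nonzero von Neumann algebra with a faithful normal tracial state. Infinite sums of operators are taken in the strong topology.

\begin{definition}
Let $X,Y$ be countable graphs, and let $u=(u_{xy})_{x\in X,y\in Y}$ be a matrix of projections in a nonzero von Neumann algebra.
\begin{enumerate}
\item $u$ is a magic unitary if each row and each column has sum $1$.
\item It is a quantum isomorphism if moreover $u_{xy}u_{x'y'}=0$ whenever exactly one of $x\sim x'$, $y\sim y'$ holds.
\item It is a strong quantum isomorphism if moreover $u_{xy}$ commutes with $u_{x'y'}$ whenever $x\sim x'$ and $y\sim y'$.
\end{enumerate}
\end{definition}

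For finite $X=Y$ these are the relations of Wang \cite{wa}, Banica \cite{ba} and Bichon \cite{bi}. In case (3) the two entries commute as soon as $x\sim x'$ or $y\sim y'$.

For finite graphs with adjacency matrices $a_X,a_Y$, condition (2) is equivalent to $a_Xu=ua_Y$. Multiplying the $(x,y')$ entry of $a_X^ku=ua_Y^k$ by $u_{xy}$ on the left and by $u_{x'y'}$ on the right gives
$$(a_X^k)_{xx'}\,u_{xy}u_{x'y'}=(a_Y^k)_{yy'}\,u_{xy}u_{x'y'}.$$
Thus $u_{xy}=0$ unless $x,y$ have the same degree, and $u_{xy}u_{x'y'}=0$ unless the distance from $x$ to $x'$ equals the distance from $y$ to $y'$.

The following argument is due to Schmidt \cite{sc}.

\begin{proposition}
If $Y$ has no $4$-cycle, every quantum isomorphism $X\to Y$ is strong.
\end{proposition}

\begin{proof}
Let $x\sim x'$, $y\sim y'$ and $y''\neq y$. If $y''\not\sim y'$ then $u_{xy}u_{x'y'}u_{xy''}=0$. Otherwise $y'$ is the only common neighbor of $y,y''$, so
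$$u_{xy}u_{x'y'}u_{xy''}=\sum_zu_{xy}u_{x'z}u_{xy''}=0.$$
Hence $u_{xy}u_{x'y'}=u_{xy}u_{x'y'}u_{xy}$, which is self-adjoint.
\end{proof}

We denote by $X'$ the graph obtained by putting a new vertex on each edge.

\begin{proposition}
Let $X,Y$ be finite and connected, with all degrees $\geq 2$. Over any given algebra, there is a strong quantum isomorphism $X\to Y$ if and only if there is a quantum isomorphism $X'\to Y'$.
\end{proposition}

\begin{proof}
A strong quantum isomorphism extends to the edges $\alpha=\{x,x'\}$ and $\beta=\{y,y'\}$ by $u_{\alpha\beta}=u_{xy}u_{x'y'}+u_{xy'}u_{x'y}$. These projections form a magic unitary, and $u_{\alpha\beta}u_{ab}=0$ when exactly one of $a\in\alpha$, $b\in\beta$ holds.

Conversely, let $u:X'\to Y'$. If $X$ is a cycle, then $Y$ is a cycle of the same length. Otherwise the original vertices are those at even distance from a vertex of degree $\geq 3$. Since degrees and distances are preserved, $u$ restricts to a quantum isomorphism $X\to Y$. By Proposition 1.1, $u_{\alpha\beta}$ commutes with the four entries $u_{ab}$ with $a\in\alpha$, $b\in\beta$. Cutting them by $u_{\alpha\beta}$ gives a $2\times 2$ magic unitary, whose entries commute. Hence $u_{xy}u_{x'y'}=u_{xy}u_{\alpha\beta}u_{x'y'}$ is self-adjoint.
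\end{proof}

The next result is proved in \cite{mr}. The fact that a trace can always be found comes from Haar integration, see \cite{bce}.

\begin{theorem}
Two finite graphs admit a quantum isomorphism over a tracial algebra if and only if they receive the same number of homomorphisms from each finite planar graph.
\end{theorem}

\section{Couplings}

The link $\lk(v)$ is the set of neighbors of $v$, and the star is $\st(v)=\lk(v)\cup\{v\}$.

\begin{definition}
A finite graph $X$ with at least two vertices is admissible if:
\begin{enumerate}
\item[(A1)] $\lk(v)\not\subset\st(s)$ for all vertices $v\neq s$.
\item[(A2)] $X\setminus\st(v)$ is connected for all $v$.
\end{enumerate}
\end{definition}

By \cite{se}, \cite{la}, these conditions say that ${\rm Out}(A_X)$ is finite. They imply that $X$ is connected, that all degrees are $\geq 2$, and that each $X\setminus\st(v)$ has at least two vertices. From now on $X,Y$ are admissible, and
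$$\Gamma=A_X,\qquad\Lambda=A_Y.$$

We use the following standard facts, see \cite{se}, \cite{gr}. A word $v_1^{k_1}\ldots v_m^{k_m}$ with nonzero exponents has $m$ syllables. It is reduced if there are no $i<j$ with $v_i=v_j$ and all intermediate letters adjacent to $v_i$. A nonempty reduced word is nontrivial. The centralizer of $v^k$, $k\neq 0$, is generated by $\st(v)$. In particular $\Gamma,\Lambda$ have infinite conjugacy classes, and trivial center.

\begin{definition}[\cite{ipr}]
A coupling is a nonzero von Neumann algebra $\M$ with a faithful normal semifinite trace $\Tr$ and a trace preserving action of $\Gamma\times\Lambda$, such that each of $\Gamma,\Lambda$ has a fundamental domain of finite trace. A fundamental domain is a projection whose translates have sum $1$.
\end{definition}

The groups are von Neumann equivalent if a coupling exists, and measure equivalent if a commutative one exists.

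Given a coupling, we fix a fundamental domain $q$ for $\Lambda$ of finite trace, and we put $q_h=h(q)$. A subgroup $B\subset\Lambda$ has the fundamental domain $\sum_kq_k$, where $k$ runs over representatives of $B\backslash\Lambda$. We denote by $\M^B$ the fixed point algebra.

\begin{lemma}
Let $f$ be a fundamental domain for $B$. For $a\in\M^B$ the number $\|a\|_B=\|af\|_2$ does not depend on $f$. It vanishes only for $a=0$, and
$$\|g(a)q_k\|_2\leq\|g(a)\|_B=\|a\|_B\qquad(g\in\Gamma,\ k\in\Lambda).$$
\end{lemma}

\begin{proof}
For two fundamental domains $f,f'$ we have
$$\|af\|_2^2=\sum_{b\in B}\|b(f')af\|_2^2=\sum_{b\in B}\|f'a\,b^{-1}(f)\|_2^2=\|f'a\|_2^2.$$
This gives the independence. If $af=0$ then $a\,b(f)=0$ for all $b$, so $a=0$. Finally $g^{-1}(f)$ is a fundamental domain, and $q_k$ is part of one.
\end{proof}

For positive $a\in\M^B$ we write $\Tr_B(a)=\Tr(faf)$. The same notation is used for subgroups of $\Gamma$.

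Two II$_1$ factors are commensurable exactly when there is a nonzero bimodule between them having finite dimension on both sides. We call such a bimodule finite. Let $R$ be the hyperfinite II$_1$ factor.

\begin{lemma}
If $H$ is a finite $L(\Gamma)$--$L(\Lambda)$ bimodule, then $B(H)\bar\otimes R$ is a coupling, the action being by conjugation on $B(H)$ and trivial on $R$.
\end{lemma}

\begin{proof}
As a right module, $H=f(\mathbb C^k\otimes\ell^2\Lambda)$ for a projection $f\in M_k\otimes L(\Lambda)$. In the factor $M_k\otimes L(\Lambda)\bar\otimes R$, the projection $f\otimes 1$ is equivalent to some $f'\in M_k\otimes R$. This identifies $B(H)\bar\otimes R$ with $B(\ell^2\Lambda)\bar\otimes f'(M_k\otimes R)f'$, compatibly with the trace and with $\Lambda$. The projection onto $\delta_1$ gives a fundamental domain of finite trace. The argument for $\Gamma$ is the same.
\end{proof}

\begin{theorem}
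Let $u:X\to Y$ be a strong quantum isomorphism over a tracial algebra $N$. The formula
$$\theta(x)=\sum_yu_{xy}\otimes y$$
defines a homomorphism from $\Gamma$ to the unitaries of $N\otimes\mathbb C[\Lambda]$, and we have an orthogonal decomposition
$$N\otimes\mathbb C[\Lambda]=\bigoplus_{g\in\Gamma}\theta(g)N.$$
Consequently $\Gamma,\Lambda$ are von Neumann equivalent. If $N=M_m(\mathbb C)$, then $H_u=\mathbb C^m\otimes\ell^2\Lambda$ is a finite bimodule, of dimension $m$ on both sides.
\end{theorem}

\begin{proof}
Each $\theta(x)$ is unitary, and Definition 1.1 shows that $\theta(x),\theta(x')$ commute for $x\sim x'$. For a nonempty reduced word we have
$$\theta(x_1^{k_1}\ldots x_r^{k_r})=\sum_{y_1\ldots y_r}u_{x_1y_1}\ldots u_{x_ry_r}\otimes y_1^{k_1}\ldots y_r^{k_r}.$$

Suppose that in a nonzero term $y_i=y_j$, with $y_l\sim y_i$ for $i<l<j$. Then $u_{x_iy_i}$ commutes with the intermediate factors, so $u_{x_iy_i}u_{x_ly_l}\neq 0$ for $i<l\leq j$. This gives $x_l\sim x_i$ for $i<l<j$ and $x_j=x_i$, a contradiction. So only reduced words appear, and the coefficient of $1\in\Lambda$ vanishes. This proves orthogonality.

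We have $1\otimes y^{\pm1}=\sum_x\theta(x)^{\pm1}u_{xy}$, and this element commutes with $N$. Hence $\sum_g\theta(g)N$ is stable under right multiplication by $N$ and by $\Lambda$, so it is the whole algebra.

Let $\Gamma$ act on $N\bar\otimes B(\ell^2\Lambda)$ through conjugation by $\theta$, and $\Lambda$ through conjugation by right translations. By the decomposition, the projection onto $\delta_1$ is a fundamental domain for both groups. For $N=M_m(\mathbb C)$ it has rank $m$ on $H_u$, so each group acts there as $m$ copies of its regular representation.
\end{proof}

\section{Extension graphs}

The extension graph $Y^e$ of \cite{kk} has as vertices the conjugates of the generators of $\Lambda$. Two distinct vertices are adjacent when they commute. The group acts by $h\cdot y=hyh^{-1}$, and the stabilizer of $y$ is its centralizer $C(y)$.

We write $y^\perp$ for the set of vertices commuting with $y$, including $y$. The type $\bar y\in Y$ is the generator conjugate to $y$. The subgraphs $h\cdot Y$ are called chambers. The set
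$$K_y=\{h\in\Lambda\mid y\in h\cdot Y\}$$
is a left coset of $C(\bar y)$.

The map $v\mapsto(\delta_v,v)$ extends to a homomorphism $\Lambda\to\mathbb Z[Y^e]\rtimes\Lambda$. We get a map $d:\Lambda\to\mathbb Z[Y^e]$, with coordinates $d_z$, such that
$$d(v^k)=k\delta_v,\qquad d(gh)=d(g)+g\cdot d(h).$$

\begin{lemma}
We have the following properties.
\begin{enumerate}
\item Commuting vertices lie in a common chamber. In particular their types are equal or adjacent.
\item If $g=v_1^{k_1}\ldots v_m^{k_m}$ with $m\geq 1$ minimal, then $d_{v_1}(g)=k_1$ and $\|d(g)\|_2^2=\sum k_i^2$.
\item If $z\notin y^\perp$, then $d_z$ is constant on $K_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may take the vertices to be $v$ and $g\cdot s$, with $v,s\in Y$. Let $\pi:\Lambda\to C(v)$ be the retraction killing the generators outside $\st(v)$. It fixes $g\cdot s$, so $s\in\st(v)$ and both vertices lie in $\pi(g)\cdot Y$.

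(2) We have $d(g)=\sum k_i\delta_{z_i}$, with $z_i=(v_1^{k_1}\ldots v_{i-1}^{k_{i-1}})\cdot v_i$. If $z_i=z_j$ with $i<j$, then $v_i=v_j$ commutes with the intermediate product, and two syllables can be merged. So the $z_i$ are distinct.

(3) For $h\in K_y$ and $s\in\st(\bar y)$, the difference $d(hs)-d(h)=\delta_{h\cdot s}$ is supported in $y^\perp$.
\end{proof}

We denote the constant in (3) by $d_z[y]$, and we put
$$\Delta(y,y')=\{z\notin y^\perp\cup y'^\perp\mid d_z[y]\neq d_z[y']\}.$$
This set is finite, and the formula for $d(gh)$ gives $\Delta(h\cdot y,h\cdot y')=h\cdot\Delta(y,y')$.

\begin{lemma}
The sets $\Delta$ detect chambers, in the following sense.
\begin{enumerate}
\item A finite set $F\subset Y^e$ with $\Delta(y,y')=\emptyset$ for all $y,y'\in F$ lies in a chamber.
\item If $y\neq y'$ have the same type $t$, then $\Delta(y,y')$ contains a vertex whose type is outside $\st(t)$.
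\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Z$ be the set of those $z$ which lie outside $y^\perp$ for some $y\in F$, and put $D(z)=d_z[y]$. This is a well defined, finitely supported function on $Z$. Choose $h$ minimizing $\sum_{z\in Z}|d_z(h)-D(z)|$.

Suppose $h\notin K_y$ for some $y\in F$. Take $g$ with fewest syllables such that $hg\in K_y$. Let $s^k$ be its first syllable, and put $z=h\cdot s$. If $z$ commuted with $y$ we would have $hs^{-k}g=z^{-k}hg\in K_y$, against minimality. So $z\in Z$ and $D(z)=d_z(hg)=d_z(h)+k$. Replacing $h$ by $hs^k$ lowers the sum, a contradiction.

(2) Choose $h\in K_y$ and $g$ with $hg\in K_{y'}$, so that $g$ has fewest syllables. Its first syllable $s^k$ has $s\notin\st(t)$, since otherwise $h$ could be replaced by $hs^k$. By Lemma 3.1 (1), $z=h\cdot s$ commutes with neither $y$ nor $y'$. Finally $d_z[y']-d_z[y]=k\neq 0$.
\end{proof}

\begin{lemma}
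Let $v\in Y$.
\begin{enumerate}
\item For $z\in Y^e\setminus\{v\}$ we have $\lk(v)\not\subset z^\perp$.
\item Each $C(v)$-invariant positive functional on $\ell^\infty(Y^e)$ is a multiple of the evaluation at $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in Y\setminus\{v\}$, let $Z_s$ be the set of those $z$ for which a finite index subgroup of $C(v)\cap C(z)$ fixes a vertex of type $s$. These sets are $C(v)$-invariant, and they cover $Y^e\setminus\{v\}$. Indeed, if $\bar z\neq v$ we take $s=\bar z$. If $\bar z=v$, the group permutes the finite set $\Delta(v,z)$, and Lemma 3.2 (2) applies.

Fix $s$. By (A1) there are $a\in\lk(v)\setminus\st(s)$ and $b\in\lk(v)\setminus\st(a)$. The group $F=\langle a,b\rangle\subset C(v)$ is free of rank $2$. The retraction $\Lambda\to F$ sends the centralizer of any vertex of type $s$ into a conjugate of $\langle b\rangle$. So the stabilizer in $F$ of any $z\in Z_s$ is virtually contained in a conjugate of $\langle b\rangle$.

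In particular $a$ does not fix $z$, which proves (1). A nonamenable group acting with amenable stabilizers has no invariant mean. Hence the functional in (2) vanishes on each $Z_s$.
\end{proof}

We say that $z$ separates $y,y'$ if these vertices lie in two different connected components of $Y^e\setminus z^\perp$. We write $\sigma(z;y,y')=1$ in this case and $0$ otherwise, and $S(y,y')=\sum_z\sigma(z;y,y')$.

\begin{lemma}
The number $S(y,y')$ is finite. It vanishes if $y,y'$ lie in a common chamber. If it vanishes, then $\Delta(y,y')=\emptyset$.
\end{lemma}

\begin{proof}
We first show that $Y\setminus z^\perp$ is connected for all $z$. Let $v=\bar z$. For $z=v$ this is (A2). For $z\neq v$, the set contains the connected set $Y\setminus\st(v)$. Each vertex of $\lk(v)$ has a neighbor in $Y\setminus\st(v)$ by (A1), and $v$ has a neighbor outside $z^\perp$ by Lemma 3.3 (1). This proves the claim, and by translation it holds for every chamber.

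Take $h_0\in K_y$ and $h_m\in K_{y'}$, joined by steps $h_{i+1}=h_iv_i^{\pm1}$. The chambers $h_i\cdot Y$ and $h_{i+1}\cdot Y$ share $h_i\cdot\lk(v_i)$, which is not inside $z^\perp$ unless $z=h_i\cdot v_i$. So only these $m$ vertices can separate $y,y'$. This gives the first two assertions.

By Lemma 3.1 (1), the function $y\mapsto d_z[y]$ is constant on each component of $Y^e\setminus z^\perp$. This gives the last assertion.
\end{proof}

\section{The magic unitary of a coupling}

We fix a coupling $\M$. The group $\Gamma\times\Lambda$ acts on the algebra $\ell^\infty(Y^e,\M)$ of bounded functions by
$$((g,h)T)(z)=(g,h)\big(T(h^{-1}\cdot z)\big).$$
This algebra contains $\ell^\infty(Y^e)$, and it contains $\M$ as the constant functions. The following map records the direction in $Y^e$ in which the powers of $x$ go to infinity.

\begin{proposition}
For $x\in X^e$ there is a unital positive map $\E:\ell^\infty(Y^e,\M)\to\M$ with the following properties.
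\begin{enumerate}
\item $\E$ is equivariant for $C(x)\times\Lambda$.
\item Let $B\subset\Lambda$ be a subgroup, and let $r\in\M^B$ be a projection fixed by $x$, with $\|r\|_B<\infty$. Then $\E(Tr)=\E(T)r$ and $\E(rT)=r\E(T)$.
\item If moreover $B=C(y)$, then $\E(\delta_z)r=0$ for all $z\notin y^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Omega=\mathbb R^{Y^e}$ with the product Gaussian measure and coordinates $\xi_z$, permuted by $\Lambda$. With $\Gamma$ acting trivially on $\Omega$, the algebra $\M\bar\otimes L^\infty(\Omega)$ is again a coupling, so Lemma 2.1 applies to it. For $\varepsilon>0$ and $n\in\mathbb N$ consider the unitaries
$$\omega(h)=\exp\Big(i\varepsilon\sum_zd_z(h)\xi_z\Big),\qquad\eta=\sum_{h\in\Lambda}q_h\otimes\omega(h),\qquad V=x^n(\eta).$$
The formula for $d(gh)$ gives $h(\eta)=\overline{\omega(h)}\,\eta$ for $h\in\Lambda$, and $\omega(h)$ is central. Also $\eta\to 1$ strongly as $\varepsilon\to 0$.

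The products of normalized Hermite polynomials form an orthonormal basis $(\chi_\alpha)$ of $L^2(\Omega)$, permuted by $\Lambda$. Here $\alpha:Y^e\to\mathbb N$ is finitely supported, and $\chi_0=1$. For $\zeta\in L^2(\M)$ we have
$$V\zeta=\sum_\alpha V_\alpha\zeta\otimes\chi_\alpha,\qquad V_\alpha=\sum_h\langle\omega(h),\chi_\alpha\rangle\,x^n(q_h).$$
For $\alpha\neq 0$ let $T_\alpha$ be the average of $T$ over the support of $\alpha$. We define
$$\E(T)=\lim_{\varepsilon\to 0}\,\lim_{n\to\infty}\,\sum_{\alpha\neq 0}V_\alpha^*T_\alpha V_\alpha$$
where both limits are weak limits along ultrafilters. This map is positive.

We have $\sum_\alpha V_\alpha^*V_\alpha=1$ and
$$V_0^*V_0=\sum_he^{-\varepsilon^2\|d(h)\|_2^2}\,x^n(q_h).$$
The coefficients tend to $0$ as $h\to\infty$, by Lemma 3.1 (2). Since $\Gamma$ has a fundamental domain, $L^2(\M)$ is a multiple of its regular representation, so $x^n(q_h)\to 0$ weakly for each $h$. Hence $V_0^*V_0\to 0$ weakly as $n\to\infty$, and $\E$ is unital.

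Call a bounded family $W$ in $\M\bar\otimes L^\infty(\Omega)$, indexed by $\varepsilon,n$, negligible if $\sup_n\|Wq_k\|_2\to 0$ as $\varepsilon\to 0$, for all $k$. The spaces $q_k\M$ span a dense subspace of $L^2(\M)$, so then $\sup_n\|W\zeta\|_2\to 0$ for all $\zeta\in L^2(\M)$. By Cauchy--Schwarz, adding a negligible family to either occurrence of $V$ does not change the limit defining $\E$.

(1) It is enough to show that $g(V)-V$ is negligible for $g\in\Lambda$ and for $g\in C(x)$. In the first case it equals $(\overline{\omega(g)}-1)V$, which is negligible. In the second case
$$g(V)-V=V\,x^n(\eta^*g(\eta)-1).$$
The element $\eta^*g(\eta)$ is fixed by $\Lambda$, so Lemma 2.1 gives
$$\|(g(V)-V)q_k\|_2\leq\|\eta^*g(\eta)-1\|_\Lambda=\|(g(\eta)-\eta)q\|_2.$$
The right side does not depend on $n$, and tends to $0$ with $\varepsilon$.

(2) We have $rV-Vr=V\,x^n(\eta^*r\eta-r)$, and $\eta^*r\eta$ is fixed by $B$. With $k$ running over representatives of $B\backslash\Lambda$,
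$$\|\eta^*r\eta-r\|_B^2=\sum_{h,k}\|q_hrq_k\|_2^2\,\|\omega(h)-\omega(k)\|_2^2.$$
This tends to $0$ by dominated convergence, because $\sum\|q_hrq_k\|_2^2=\|r\|_B^2$. So $rV-Vr$ is negligible, and $\E(Tr)=\E(T)r$. The other formula follows by taking adjoints.

(3) By (1) we may assume $y\in Y$. The sum of $|\langle\omega(h),\chi_\alpha\rangle|^2$ over the $\alpha$ not supported in $y^\perp$ is
$$\pi(h)=1-\exp\Big(-\varepsilon^2\sum_{z'\notin y^\perp}d_{z'}(h)^2\Big).$$
For $c\in B$ the vector $d(c)$ is supported in the $c$-invariant set $y^\perp$, so $\pi(ch)=\pi(h)$. Hence $\Pi=\sum\pi(h)q_h$ belongs to $\M^B$. For $z\notin y^\perp$, the sum defining $\E(\delta_z)$ is at most $x^n(\Pi)$. As in (2), dominated convergence gives $\|\Pi^{1/2}r\|_B\to 0$, so $x^n(\Pi)^{1/2}r$ is negligible. Thus $r\E(\delta_z)r=0$.
\end{proof}

\begin{theorem}
For $x\in X^e$ and $y\in Y^e$, there is a largest projection $U_{xy}$ among those which are fixed by $C(x)\times C(y)$ and have finite $\Tr_{C(y)}$. The same projection is obtained by using $\Tr_{C(x)}$. The matrix $U$ is a strong quantum isomorphism $X^e\to Y^e$, and
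$$(g,h)(U_{xy})=U_{g\cdot x,h\cdot y}.$$
\end{theorem}

\begin{proof}
Let $Z$ be the supremum of the $C(x)\times C(y)$-invariant projections with finite $\Tr_{C(y)}$. Define $Z'$ in the same way with $\Tr_{C(x)}$.

Let $\Phi:\ell^\infty(Y^e)\to\M^{C(x)}$ be any unital positive $\Lambda$-equivariant map. One is given by Proposition 4.1. The element $b=\Phi(\delta_y)$ is fixed by $C(x)\times C(y)$. With $k$ running over representatives of $C(y)\backslash\Lambda$,
$$\Tr_{C(y)}(b)=\sum_k\Tr\big(q\,\Phi(\delta_{k^{-1}\cdot y})\,q\big)\leq\Tr(q).$$
Applying this to the spectral projections of $b$ gives $b\leq Z$.

Now let $r$ be an invariant projection with finite $\Tr_{C(x)}$. The positive functional $f\mapsto\Tr_{C(x)}(r\Phi(f)r)$ is $C(y)$-invariant. By Lemma 3.3 (2) it vanishes on $1-\delta_y$, so $br=r$. Thus $Z'\leq b\leq Z$.

Exchanging the two groups gives $Z\leq Z'$. So $U_{xy}=Z=Z'$ has both traces finite, and
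\begin{equation}\label{atom}
\Phi(\delta_y)=U_{xy}
\end{equation}
for every $\Phi$ as above. It follows that $\sum_yU_{xy}\leq 1$, and similarly $\sum_xU_{xy}\leq 1$. Equivariance of $U$ is clear from its definition.

We show next that the projection $r=1-\sum_yU_{xy}$ is zero. It is fixed by $C(x)\times\Lambda$. For $y\in Y$, Proposition 4.1 with the groups exchanged gives a unital positive $\Gamma$-equivariant map $\Psi_y:\ell^\infty(X^e)\to\M^{C(y)}$. Extend this family to $Y^e$ by $\Psi_{h\cdot y}=h\circ\Psi_y$. For $f\in\ell^\infty(X^e)$, the function $T_f(y)=\Psi_y(f)$ is then fixed by $\Lambda$, and $g(T_f)=T_{g(f)}$ for $g\in\Gamma$. Hence, with $\E$ the map associated to $x$,
$$f\mapsto\Tr_\Lambda(\E(T_f))$$
is a $C(x)$-invariant positive functional. By Lemma 3.3 (2) it vanishes at $f=1-\delta_x$. For this $f$, the analogue of \eqref{atom} gives $T_f(y)=1-U_{xy}\geq r$. So $\E(r)=0$. But $\E(r)=r$ by Proposition 4.1 (2), so $r=0$. By symmetry $U$ is a magic unitary.

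Finally let $x\sim x'$. Then $r=U_{x'y'}$ is fixed by $x$, so Proposition 4.1 (2) and (3) apply with $B=C(y')$. The first gives
$$U_{xy}r=\E(\delta_yr)=rU_{xy}.$$
The second shows that this product vanishes for $y\notin y'^\perp$. It also vanishes for $y=y'$, since $x\neq x'$. So it vanishes unless $y\sim y'$. The same argument with the groups exchanged completes the proof.
\end{proof}

\section{Classification}

It remains to pass from the infinite graphs $X^e,Y^e$ to $X,Y$.

\begin{lemma}
If $U_{aa'}U_{bb'}\neq 0$, then $S(a,b)=S(a',b')$.
\end{lemma}

\begin{proof}
Fix $z\in X^e$, $z'\in Y^e$, and put $Z=U_{zz'}$. We have $U_{cc'}Z=0$ when exactly one of $c\in z^\perp$, $c'\in z'^\perp$ holds. We claim that
\begin{equation}\label{sep}
\sum_c\sigma(z;a,c)\,U_{cb'}Z=\sum_{c'}\sigma(z';c',b')\,U_{ac'}Z.
\end{equation}

If $a\in z^\perp$ or $b'\in z'^\perp$, both sides vanish. Otherwise let $D$ be the component of $a$ in $X^e\setminus z^\perp$, and $D'$ that of $b'$ in $Y^e\setminus z'^\perp$. Put
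$$P_c=\sum_{c'\in D'}U_{cc'}\quad(c\in D),\qquad P'=\sum_{c\in D}U_{cb'}.$$
The two sides of \eqref{sep} are $(1-P')Z$ and $(1-P_a)Z$.

If $c\sim c_1$ in $D$, then $P_c(1-P_{c_1})Z=0$, since no edge joins $D'$ to another component. As $P_c$ and $P_{c_1}$ commute, we get $P_cZ=P_{c_1}Z$. So $P_cZ$ does not depend on $c\in D$, and
$$P'P_aZ=\sum_{c\in D}U_{cb'}P_cZ=P'Z.$$
By symmetry $P_aP'Z=P_aZ$. These two equalities give $Z(P_a-P')^2Z=0$, which proves \eqref{sep}.

Multiply \eqref{sep} by $U_{aa'}$ on the left and by $U_{bb'}$ on the right, and sum over $z'$:
$$\sigma(z;a,b)\,U_{aa'}U_{bb'}=\sum_{z'}\sigma(z';a',b')\,U_{aa'}U_{zz'}U_{bb'}.$$
The sum on the right is finite, by Lemma 3.4. Summing over $z$ gives the result.
\end{proof}

\begin{theorem}
In any coupling, the von Neumann algebra generated by the $U_{xy}$ contains a common fundamental domain $e$ for $\Gamma$ and $\Lambda$, of finite trace. The matrix $(U_{xt}\,e)_{x\in X,t\in Y}$ is a strong quantum isomorphism over $e\M e$.
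\end{theorem}

\begin{proof}
In this proof $x,x'$ range over $X$, and $y,y'$ over $Y^e$. By Lemmas 5.1 and 3.4,
\begin{equation}\label{comp}
U_{xy}U_{x'y'}\neq 0\quad\Longrightarrow\quad\Delta(y,y')=\emptyset.
\end{equation}
By Lemma 3.2 (1) the vertices $y,y'$ then lie in a common chamber. So their types are equal, or adjacent, exactly when $x,x'$ are. Put
$$w_{xt}=\sum_{\bar y=t}U_{xy},\qquad Q_y=\sum_{x\in X}U_{xy}.$$

The rows of $w$ have sum $1$, and its columns consist of orthogonal projections. Adding all entries gives $|X|\leq|Y|$. By symmetry we have equality, so the columns have sum $1$. Thus $w$ is a strong quantum isomorphism $X\to Y$.

For $t\in Y$, the $U_{xy}$ with $\bar y=t$ form a partition of unity. Let $\mathcal A_t$ be the commutative von Neumann algebra which they generate. If $t\sim t'$, then $\mathcal A_t$ and $\mathcal A_{t'}$ commute, since two generators with nonzero product have $x\sim x'$. We claim that each $Q_y$ commutes with all the $\mathcal A_t$.

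For $z\in Y^e$ of type $s$, for $k\in\mathbb Z$ and for $t\notin\st(s)$, put
$$E_z^k=\sum\{Q_y\mid\bar y=t,\ d_z[y]=k\}.$$
As $k$ varies this is a partition of unity. It does not depend on $t$, because by \eqref{comp} the projections obtained from $(t,k)$ and $(t',k')$ are orthogonal when $k\neq k'$. Let $\mathcal D_s$ be the von Neumann algebra generated by the $E_z^k$ with $\bar z=s$. Then
$$\mathcal D_s\subset\mathcal A_t\quad\mbox{for all }t\notin\st(s).$$
By Lemma 3.2 (2), $Q_y$ is the infimum of the $E_z^{d_z[y]}$ with $\bar z\notin\st(\bar y)$. So it is enough to show that $\mathcal D_s$ commutes with each $\mathcal A_t$. There are three cases:
\begin{enumerate}
\item If $t\notin\st(s)$, this is clear.
\item If $t\in\lk(s)$, then $t$ has a neighbor $t'\notin\st(s)$ by (A1), and $\mathcal D_s\subset\mathcal A_{t'}$ commutes with $\mathcal A_t$.
\item Let $t=s$. Each $\mathcal D_{s'}$ lies in some $\mathcal A_{t'}$ with $t'\neq s$, since $Y\setminus\st(s')$ has at least two vertices. So $\mathcal D_s$ commutes with all $\mathcal D_{s'}$, hence with all $Q_y$. It also commutes with $w_{xs}=1-\sum_{t'\neq s}w_{xt'}$. Thus it commutes with the generators $U_{xy}=w_{xs}Q_y$ of $\mathcal A_s$.
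\end{enumerate}

This proves the claim. The products $\prod_{t\in Y}Q_{y_t}$, where $y_t$ has type $t$, therefore form a partition of unity. By \eqref{comp} and Lemma 3.2 (1), such a product vanishes unless there is $h\in\Lambda$ with $y_t=h\cdot t$ for all $t$. This $h$ is unique, since $\Lambda$ has trivial center. Hence
$$e=\prod_{t\in Y}Q_t$$
is a fundamental domain for $\Lambda$, and $\Tr(e)=\Tr(q)$ by Lemma 2.1. It commutes with $w$, so $w_{xt}e=U_{xt}e$ is a strong quantum isomorphism over $e\M e$.

Finally, $e$ is the spectral projection of $\sum_{x\in X,t\in Y}U_{xt}$ at the value $|X|=|Y|$. This description is symmetric in the two groups, so $e$ is also a fundamental domain for $\Gamma$.
\end{proof}

We can now prove the main result.

\begin{theorem}
Let $X,Y$ be admissible graphs.
\begin{enumerate}
\item Every finite $L(A_X)$--$L(A_Y)$ bimodule has the same integer dimension on both sides. One of dimension $m$ exists if and only if there is a strong quantum isomorphism $X\to Y$ over $M_m(\mathbb C)$.
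\item $A_X,A_Y$ are von Neumann equivalent if and only if there is a strong quantum isomorphism over a tracial algebra, if and only if $X',Y'$ receive the same number of homomorphisms from each finite planar graph.
\item $A_X,A_Y$ are measure equivalent if and only if $X\simeq Y$. The factor $L(A_X)$ is isomorphic to the amplification $L(A_Y)^\lambda$ if and only if $X\simeq Y$ and $\lambda=1$.
\end{enumerate}
If the graphs have no $4$-cycles, the word ``strong'' and the subdivisions can be omitted.
\end{theorem}

\begin{proof}
(1) Let $H$ be a finite bimodule, and take the coupling $B(H)\bar\otimes R$. Conjugation by a unitary of $R$ preserves the trace and commutes with both actions, so it fixes each $U_{xy}$. Hence the $U_{xy}$ and $e$ lie in $B(H)$. Having finite trace, $e$ has finite rank $m$. As $e$ is a common fundamental domain, each group acts on $H$ as $m$ copies of its regular representation. Theorem 5.1 gives a strong quantum isomorphism over $eB(H)e=M_m(\mathbb C)$. The converse is Theorem 2.1.

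(2) The first equivalence is given by Theorems 2.1 and 5.1, and the second by Proposition 1.2 and Theorem 1.1.

(3) If $e\M e$ is commutative, a character turns the quantum isomorphism into an isomorphism of graphs. An isomorphism $L(A_X)\simeq L(A_Y)^\lambda$ gives a bimodule of dimensions $\lambda^{-1}$ and $\lambda$, so (1) applies with $m=\lambda=1$. The converses are trivial.

The last assertion follows from Proposition 1.1 and Theorem 1.1.
\end{proof}

\begin{corollary}
Every finite index subfactor of $L(A_X)$ has integer index.
\end{corollary}

\begin{proof}
The $L^2$ space of the basic construction is a finite bimodule over $L(A_X)$, whose dimension is the index.
\end{proof}

The bimodules of Theorem 2.1 remember the quantum permutations they come from.

\begin{corollary}
The bimodule maps $H_u\to H_{u'}$ are the operators $T\otimes 1$ with $Tu_{xy}=u'_{xy}T$ for all $x,y$.
\end{corollary}

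\begin{proof}
Such operators are clearly bimodule maps. For the converse, by passing to $u\oplus u'$ it is enough to consider a unitary bimodule map of $H_u$.

For $x\in X$ and $t\in Y$, the projection $u_{xt}\otimes 1_{C(t)}$ is fixed by $C(x)\times C(t)$ and has finite $\Tr_{C(t)}$, so it lies under $U_{xt}$. For fixed $x$, the distinct $\Lambda$-translates of these projections have sum $1$, so we have equality. Hence $w_{xt}=u_{xt}\otimes 1$, and $e$ is the projection onto $\mathbb C^m\otimes\delta_1$.

A unitary bimodule map induces an automorphism of the coupling $B(H_u)$, so it commutes with $e$ and $w$. As it also commutes with $\Lambda$, it has the stated form.
\end{proof}

For $X=Y$, composing two maps $\theta$ corresponds to the comultiplication $\sum_yu_{xy}\otimes u'_{yz}$. So the finite dimensional representations of Bichon's Hopf algebra of $X$ form a full tensor subcategory of the bimodules over $L(A_X)$. If $X$ consists of $n\geq 2$ paths of length $3$ with common endpoints, any $n\times n$ magic unitary permutes the paths. The category then contains the representations of Wang's algebra $A_s(n)$.

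\section{Linear systems}

Consider a finite system of equations over $\mathbb Z_2$, with nonempty sets of variables $J_i$:
$$\sum_{j\in J_i}a_j=b_i.$$
An operator solution is a family of self-adjoint unitaries $O_j$, which commute within each $J_i$ and satisfy $\prod_{j\in J_i}O_j=(-1)^{b_i}$.

The system has a solution over a matrix algebra exactly when its game has a perfect finite dimensional strategy \cite{cm}. It has one over a tracial algebra exactly when the game has a perfect commuting operator strategy \cite{cls}. In these terms, Slofstra's results in \cite{s1}, \cite{s2} are as follows.

\begin{theorem}
It is undecidable whether a system has a solution over a matrix algebra, and whether it has one over a tracial algebra. Some systems have a solution of the second kind, and none of the first.
\end{theorem}

We now encode systems by admissible graphs.

Let $G_b$ have a vertex $(j,\alpha)$ for each variable $j$ and each $\alpha\in\mathbb Z_2$, and a vertex $(i,f)$ for each solution $f\in\mathbb Z_2^{J_i}$ of equation $i$. Join $(i,f)$ to $(j,f(j))$ for all $j\in J_i$. The first coordinate of a vertex is called its color, and we number the colors $1,\ldots,c$. Let $G_0$ be the graph of the homogeneous system, and let $\kappa\geq 2$ exceed all degrees in $G_0$ and $G_b$.

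Add to $G_b$ two new vertices, called poles. Join each vertex of color $r$ to each pole by $r\kappa$ parallel edges, and join the two poles by $2(c+1)\kappa$ parallel edges. Finally replace each edge by a path of length $3$. The result is a graph $X_b$. We build $X_0$ from $G_0$ in the same way.

\begin{proposition}
The graphs $X_0,X_b$ are admissible, and have no $4$-cycles. Over any given algebra, there is a quantum isomorphism $X_0\to X_b$ if and only if the system has an operator solution.
\end{proposition}

\begin{proof}
The girth is at least $6$ and all degrees are at least $2$, which gives (A1). Before subdivision, the graph stays connected when any one vertex is removed. After subdivision each star contains exactly one old vertex, and what remains of each path stays attached to another old vertex. This gives (A2).

Given an operator solution, let $p_j^\alpha$ be the spectral projection of $O_j$ at $(-1)^\alpha$, and let $p_i^f=\prod_{j\in J_i}p_j^{f(j)}$. The $p_i^f$ with $f$ solving equation $i$ form a partition of unity. Put
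$$u_{(j,\alpha),(j,\beta)}=p_j^{\alpha+\beta},\qquad u_{(i,f),(i,g)}=p_i^{f+g}.$$

Let $u$ fix the poles and the paths between them. Assign each other path to one of its endpoints: to $(i,f)$ if it comes from an edge of $G_0$ or $G_b$, and to the endpoint which is not a pole otherwise. For two vertices $x,y$ of the same color, the paths assigned to $x$ and to $y$ are in natural bijection. Give to corresponding inner vertices the entry $u_{xy}$, and set all remaining entries to $0$.

This is a magic unitary. Condition (2) of Definition 1.1 holds for the first two edges of an assigned path by orthogonality in rows and columns. For the last edge it is trivial at a pole. At a variable it follows from the fact that $p_i^{f+g}p_j^{\alpha+\beta}=0$ unless $f(j)+\alpha=g(j)+\beta$.

Conversely, a quantum isomorphism preserves degrees, hence colors. It also preserves distance $3$, hence adjacency in $G_0,G_b$. Put $O_j=u_{(j,0),(j,0)}-u_{(j,0),(j,1)}$. For $j\in J_i$ we have $u_{(i,0),(i,g)}u_{(j,0),(j,\beta)}=0$ unless $\beta=g(j)$, so
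$$O_j=\sum_g(-1)^{g(j)}u_{(i,0),(i,g)}.$$
These elements commute within $J_i$, and their product is $(-1)^{b_i}$.
\end{proof}

The Mermin--Peres system \cite{me} has nine variables in a square. The rows and the first two columns have sum $0$, and the last column has sum $1$. Adding all the equations shows that there is no scalar solution. The Pauli matrices give a solution over $M_4(\mathbb C)$:
$$\begin{pmatrix}
1\otimes\sigma_3&\sigma_3\otimes 1&\sigma_3\otimes\sigma_3\\
\sigma_1\otimes 1&1\otimes\sigma_1&\sigma_1\otimes\sigma_1\\
\sigma_1\otimes\sigma_3&\sigma_3\otimes\sigma_1&\sigma_2\otimes\sigma_2
\end{pmatrix}$$

\begin{theorem}
For admissible graphs $X,Y$ we have the following.
\begin{enumerate}
\item It is undecidable whether $L(A_X),L(A_Y)$ are commensurable.
\item It is undecidable whether $A_X,A_Y$ are von Neumann equivalent.
\item For some pair the groups are von Neumann equivalent, but the factors are not commensurable.
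\item For some pair $L(A_X)$ is a subfactor of index $16$ in $M_4(L(A_Y))$, but the groups are neither measure equivalent nor quasi-isometric.
\end{enumerate}
\end{theorem}

\begin{proof}
The first three assertions follow from Theorem 5.2, Proposition 6.1 and Theorem 6.1. For the last one take the Mermin--Peres system. Theorem 5.2 gives a bimodule of dimension $4$ on both sides, and shows that the groups are not measure equivalent. In particular they are not isomorphic. By \cite{hu}, quasi-isometric right-angled Artin groups with finite outer automorphism groups are isomorphic.
\end{proof}

In the last example, the commensurability becomes an isomorphism after a finite extension.

\begin{theorem}
Let $X,Y$ be the graphs of the Mermin--Peres system. There are actions of $\mathbb Z_2^2$ on $X$ and $Y$, and a trace preserving $*$-isomorphism
$$\mathbb C[A_X\rtimes\mathbb Z_2^2]\simeq\mathbb C[A_Y\rtimes\mathbb Z_2^2].$$
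Thus these two finitely presented groups have the same full $C^*$-algebra, reduced $C^*$-algebra and von Neumann algebra. They are neither measure equivalent nor quasi-isometric.
\end{theorem}

\begin{proof}
Let $F\simeq\mathbb Z_2^2$ be the group generated by $\sigma_3\otimes 1$ and $1\otimes\sigma_3$. Its elements form an orthonormal basis of the diagonal algebra, which is also its commutant in $M_4$.

For $l\in F$ we have $lO_jl=(-1)^{l_j}O_j$, and $(l_j)$ solves the homogeneous system. Adding this solution defines actions of $F$ on $X$ and $Y$. The quantum isomorphism of Proposition 6.1 satisfies
\begin{equation}\label{cov}
l\,u_{xy}\,l=u_{l(x),y}=u_{x,l(y)}.
\end{equation}

Let $\mathcal B\subset M_4\otimes\mathbb C[\Lambda]$ be the fixed point algebra of the diagonal action $a\otimes h\mapsto lal\otimes l(h)$. By \eqref{cov} we have $\theta(g)\in\mathcal B$ and $l\,\theta(g)\,l=\theta(l(g))$. Taking fixed points in the decomposition of Theorem 2.1 shows that the unitaries $\theta(g)l$ form an orthonormal linear basis of $\mathcal B$. Thus
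$$\mathcal B\simeq\mathbb C[\Gamma\rtimes F]$$
as tracial $*$-algebras.

Let $p\in M_4$ be the projection onto the constant vector. The four projections $lpl$ form a partition of unity, so
$$u'_{yy'}=\sum_{l(y)=y'}lpl$$
is a strong quantum isomorphism $Y\to Y$. It also satisfies \eqref{cov}. The same argument, applied to $u'$, gives $\mathcal B\simeq\mathbb C[\Lambda\rtimes F]$.

The last assertion follows from Theorem 6.2 (4), since measure equivalence and quasi-isometry are unchanged by passing to subgroups of finite index.
\end{proof}

Some restriction on the graphs is needed in Theorem 5.2, because doubling $X$ along a star gives a subgroup of index $2$ in $A_X$. However, the proof of Theorem 4.1 uses only (A1). We do not know whether, under this assumption alone, every strong quantum isomorphism of extension graphs implies von Neumann equivalence.

\end{document}
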